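\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\PV}{PV}
\DeclareMathOperator{\dv}{div}

\title{The boundary H\"older estimate for the Boltzmann equation without cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a H\"older estimate up to the boundary, grazing set included, for bounded solutions of the Boltzmann equation without cut-off whose mass and energy densities are under control. For specular reflection, it holds in every smooth bounded domain and for every order $2s\in(0,2)$ of the angular singularity. For diffuse and Maxwell reflection, it holds if the domain is convex or $s\ge 1/2$. The proof combines Liouville theorems with a blowup at scales adapted to the curvature of the wall.
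\end{abstract}
\maketitle

\section{Introduction}

We consider the Boltzmann equation in a bounded domain $\Omega\subset\R^d$, $d\ge2$, with $C^\infty$ boundary,
\begin{equation}\label{e:boltzmann}
f_t+v\cdot\nabla_xf=Q(f,f):=\int_{\R^d}\int_{\mathbb S^{d-1}}\big(f(v_*')f(v')-f(v_*)f(v)\big)|v-v_*|^\gamma b(\cos\theta)\dd\sigma\dd v_*,
\end{equation}
for $t\in(0,T)$. Here $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. There is no cut-off: $b(\cos\theta)\approx|\sin(\theta/2)|^{-(d-1)-2s}$ with $s\in(0,1)$. Our main result is a H\"older estimate for $f$ which holds up to $\partial\Omega$.

Let $n=n(x)$ be the \emph{inward} unit normal and $\RR_xv=v-2(v\cdot n)n$. Given $\iota\in[0,1]$, we impose
\begin{equation}\label{e:bc}
f(t,x,v)=(1-\iota)f(t,x,\RR_xv)+\iota\,\Theta(t,x,v)\qquad\text{for }x\in\partial\Omega,\ v\cdot n>0.
\end{equation}
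Specular reflection is the case $\iota=0$. Maxwell reflection ($0<\iota<1$) and diffuse reflection ($\iota=1$) correspond to
\begin{equation}\label{e:diffuse}
\Theta(t,x,v)=\mathcal M(x,v)\int_{v_*\cdot n<0}f(t,x,v_*)|v_*\cdot n|\dd v_*,
\end{equation}
where $\mathcal M$ is a bounded Lipschitz function, typically a wall Maxwellian. The \emph{grazing set} is $\{x\in\partial\Omega,\ v\cdot n=0\}$. Throughout the article we assume that
\begin{equation}\label{e:cases}
\iota=0,\qquad\text{or}\qquad\Omega\text{ is convex},\qquad\text{or}\qquad s\ge1/2.
\end{equation}

\begin{defn}[Solutions]\label{d:solution}
A solution is a bounded function $f$ on the open set $(0,T)\times\Omega\times\R^d$, such that $f$, $\nabla_{t,x,v}f$ and $D_v^2f$ are continuous and the equation holds there. The condition \eqref{e:bc} means that
\[ f(t,x+yn,v)-(1-\iota)f(t,x+yn,\RR_xv)\to\iota\,\Theta(t,x,v)\qquad\text{as }y\to0^+, \]
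in $L^1_{loc}$ of the set $\{0<t<T,\ x\in\partial\Omega,\ v\cdot n>0\}$.
\end{defn}

No continuity up to the boundary is assumed. The outgoing trace in \eqref{e:diffuse} exists by Lemma~\ref{l:outgoing}.

\begin{thm}[The boundary H\"older estimate]\label{t:boltzmann}
Let $s\in(0,1)$, $\gamma\in(-d,1]$ and $\gamma+2s<2$. Assume \eqref{e:cases}, and if $\iota>0$ assume also $\gamma+2s\ge0$. Let $f\ge0$ solve \eqref{e:boltzmann}--\eqref{e:diffuse}, and suppose that for all $(t,x)$,
\[ 0<m_0\le\int f\dd v\le M_0,\qquad\int f|v|^2\dd v\le E_0. \]
Then, for every $t_*>0$ and $R>0$,
\[ \|f\|_{C^\alpha((t_*,T)\times\overline\Omega\times B_R)}\le C. \]
The constants $\alpha>0$ and $C$ depend only on $d$, $s$, $\gamma$, $b$, $\Omega$, $\iota$, $\mathcal M$, $t_*$, $R$, $m_0$, $M_0$, $E_0$ and an upper bound for $\|f\|_{L^\infty}$.
\end{thm}

\begin{remark}
Let $\gamma+2s>0$ and assume in addition $\int f\log f\dd v\le H_0$. For their class of weak solutions, with specular or diffuse reflection, Ouyang and Silvestre \cite[Theorem 1.1]{OS} prove that $f\le C(1+t^{-d/(2s)})$, with $C$ determined by $m_0,M_0,E_0,H_0$. If $f$ also belongs to that class, the estimate of Theorem~\ref{t:boltzmann} therefore depends on $f$ through these four hydrodynamic bounds only.
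\end{remark}

We deduce Theorem~\ref{t:boltzmann} from a result about linear equations
\begin{equation}\label{e:main}
f_t+v\cdot\nabla_xf=\LL f+h,\qquad\LL f(v)=\PV\int_{\R^d}(f(v')-f(v))K(t,x,v,v')\dd v'.
\end{equation}
We often omit $(t,x)$ in the kernel, and we write $\Gamma(\varphi)(v)=\int(\varphi(v')-\varphi(v))^2K(v,v')\dd v'$.

\begin{defn}[The class of kernels]\label{d:class}
A measurable kernel $K\ge0$ is admissible if for every $R>0$ there are $0<\lambda<\Lambda$ such that the following holds for all $(t,x)$, $v\in B_R$, $r>0$, $|e|=1$, and $\varphi$ supported in $B_R$.
\begin{itemize}
\item \textsc{(Symmetry)} $K(v,v+\xi)=K(v,v-\xi)$.
\item \textsc{(Upper bounds)} $\int_{|\xi|>r}\big(K(v,v+\xi)+K(v+\xi,v)\big)\dd\xi\le\Lambda r^{-2s}$.
\item \textsc{(Non-degeneracy)} $\int_{B_r}(\xi\cdot e)^2K(v,v+\xi)\dd\xi\ge\lambda r^{2-2s}$.
\item \textsc{(Coercivity)} $\int_{\R^d}\Gamma(\varphi)\dd v\ge\lambda\|\varphi\|_{\dot H^s}^2-\Lambda\|\varphi\|_{L^2}^2$ if $\varphi$ is Lipschitz.
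\item \textsc{(Cancellation)} $|\int_{\R^d}\LL\varphi\dd v|\le\Lambda\|\varphi\|_{L^1}$ if $\varphi\in C^{1,1}$. Moreover, the function $K^a(\xi)=K(v,v+\xi)-K(v+\xi,v)$ satisfies $|\PV\int_{B_1}K^a\dd\xi|\le\Lambda$ and, if $s\ge1/2$ and $r\le1$, $|\PV\int_{B_r}\xi K^a\dd\xi|\le\Lambda(1+r^{1-2s})$.
\end{itemize}
\end{defn}

\begin{ass}[Continuity of coefficients]\label{a:cont}
For $z=(t,x,v)$, let $K_z(\xi)=K(t,x,v,v+\xi)$. For every $R$ there is a modulus of continuity $\varpi$ such that, whenever $v_1,v_2\in B_R$ and $r>0$,
\[ \int_{|\xi|>r}|K_{z_1}(\xi)-K_{z_2}(\xi)|\dd\xi\le r^{-2s}\varpi(|z_1-z_2|). \]
\end{ass}

\begin{thm}[The linear estimate]\label{t:linear}
Let $s\in(0,1)$, $\alpha_1\in(0,1)$, and assume \eqref{e:cases}. Let $K$ be admissible and satisfy Assumption~\ref{a:cont}. If $f$ solves \eqref{e:main} and \eqref{e:bc}, then
\[ \|f\|_{C^\alpha((t_*,T)\times\overline\Omega\times B_R)}\le C\left(\|f\|_{L^\infty}+\|h\|_{L^\infty(|v|<R+2)}+\|\Theta\|_{C^{\alpha_1}(|v|<R+2)}\right), \]
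where $\Theta=0$ if $\iota=0$. The constants $\alpha>0$ and $C$ depend only on $d$, $s$, $\Omega$, $\iota$, $\alpha_1$, $t_*$, $R$, and on $\lambda$, $\Lambda$, $\varpi$ in $B_{R+2}$.
\end{thm}

\begin{remark}
For second order equations, specular reflection is handled by flattening the wall and extending the solution by mirror symmetry. This creates a force which jumps across the wall. When $s<1/2$, that term has higher order than the diffusion. At small scales, a particle then bounces many times on the wall of a convex domain before it feels the diffusion, and it leaves a concave wall at once. The range $s<1/2$ contains every inverse power law in dimension three with $\gamma+2s>0$. In this range we know of no earlier continuity result at a curved wall, even for $\LL=-(-\Delta_v)^s$.
\end{remark}

\begin{remark}
Assumption~\ref{a:cont} costs nothing for the Boltzmann equation. Its kernel is an average of $f$ in velocity, so estimates away from the grazing set are enough to make it continuous. Those estimates are proved for measurable kernels.
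\end{remark}

\subsection{Boundary regularity for kinetic equations}

Without boundary, Imbert and Silvestre proved that hydrodynamic bounds imply H\"older \cite{ISwhi} and then $C^\infty$ estimates \cite{ISglobal}. The extension to domains is listed as an open problem in \cite{ISsurvey,Sopen}, and again in \cite{KW2}. Conditional $L^\infty$ bounds in a domain are obtained in \cite{OS} and decay estimates in \cite{IL}; see \cite{Deng} for the well-posedness theory. Ouyang and Silvestre \cite{OS} state the expectation that H\"older continuity holds up to the boundary. Theorem~\ref{t:boltzmann} confirms it in the cases \eqref{e:cases}.

Much more is known for second order diffusion. The mirror extension is used in \cite{GHJO}, and boundary H\"older estimates with rough coefficients are proved in \cite{Sbdry,Zhu,KW2}. Optimal regularity is obtained, by blowup arguments, by Ros-Oton and Weidner \cite{RW} for specular reflection and by Kim and Weidner \cite{KW1,KW2} for diffuse and Maxwell reflection. In all these works the force due to the curvature is of lower order. For the equation with cut-off, non-convex walls can create discontinuities \cite{Kim}, and H\"older estimates with specular reflection are known in special geometries, see \cite{AL} and its references.

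Our method comes from the Schauder estimate of Imbert and Silvestre \cite{ISschauder}, who build on work of Serra \cite{Serra}. One rescales at the worst scale, passes to a weak limit in the kernels, and contradicts a Liouville theorem. We replace their kinetic H\"older norms by weighted oscillations that follow the bouncing trajectories. At a convex wall and for $s<1/2$, the blowup limit depends on the normal position and velocity through an energy only. It then solves a kinetic equation \emph{without boundary}, with $d+2$ velocity variables.

Several other ingredients are borrowed. De Giorgi's iteration is combined with velocity averaging as in \cite{GIMV}, and we truncate by growing functions as in \cite{CCV}. Lemma~\ref{l:averaging} is an $L^1$ variant of Bouchut's hypoelliptic estimates \cite{Bouchut}. Averaging over fast Hamiltonian orbits is a classical idea \cite{FW}, and the words gliding and diffractive come from the propagation of singularities \cite{MS}. For $\iota>0$, we use the dissipation at the wall and treat \eqref{e:diffuse} as a datum, as in \cite{KW2}.

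\subsection{Remaining questions}

Our exponent is not explicit and depends on $R$. We do not address higher regularity or bounce-back reflection. The case where $\iota>0$, $s<1/2$ and $\Omega$ is not convex is not covered. We expect that continuity can fail there, but we do not prove it.

\subsection{Organization of the article}

Section~\ref{s:away} contains the estimates away from the grazing set. In Section~\ref{s:weights}, we introduce coordinates and weights at a grazing point. Section~\ref{s:rescaled} gives estimates for the rescaled equations which are uniform in the strength of the force. Two Liouville theorems are proved in Section~\ref{s:liouville}. The blowup argument and the proofs of the main theorems are in Section~\ref{s:blowup}.

\section{Estimates away from the grazing set}\label{s:away}

In this section $K$ is admissible, $\iota\in[0,1]$ is arbitrary, and Assumption~\ref{a:cont} is not used.

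\subsection{Notation and the interior estimate}

We write
\[ \kappa=\frac1{2s},\qquad\TT=\partial_t+v\cdot\nabla_x. \]
Let $y(x)$ be the signed distance to $\partial\Omega$, positive in $\Omega$, and let $n=\nabla y$ near $\partial\Omega$. We normalize the sum of the three norms on the right in Theorem~\ref{t:linear} to be at most one. Base points satisfy $t\ge t_*$ and $|v|\le R+1$. The positive constants $C,c,\alpha,\sigma$ depend on the data of that theorem and may change from line to line. We denote by $\osc(z_0,\delta)$ the oscillation of $f$ in the half ball $\{|z-z_0|\le\delta,\ t\le t_0,\ x\in\Omega\}$. Kinetic cylinders are
\[ Q_r(z_0)=\{t_0-r^{2s}<t\le t_0,\ |x-x_0-(t-t_0)v_0|<r^{1+2s},\ |v-v_0|<r\}. \]

Since $-2\varphi\LL\varphi=\Gamma(\varphi)-\LL(\varphi^2)$, admissible kernels satisfy the hypotheses of the interior H\"older estimate \cite[Theorem 1.5]{ISwhi}. After scaling, it gives $\alpha_0\in(0,s]$ such that
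\begin{equation}\label{e:interior}
\osc_{Q_\varrho(z)}f\le C(\varrho/r)^{\alpha_0}\qquad\text{if }\varrho\le r\le1/2\text{ and }Q_r(z)\subset(0,T)\times\Omega\times\R^d.
\end{equation}
Taking $r=c\,y(x)^\kappa$ and $\varrho=C\delta^{1/(1+2s)}$, we get
\begin{equation}\label{e:interior2}
\osc(z,\delta)\le C\,y(x)^{-C}\delta^\alpha.
\end{equation}

\subsection{A comparison principle}

Let $\varphi$ be smooth, with growth at most $|v|^s$ in velocity, and let $P=(f-\varphi)_+$. Where $P>0$ we have $\LL(f-\varphi)\le\LL P$, and where $P=0$ we have $\LL(P^2)=\Gamma(P)$. Therefore
\begin{equation}\label{e:kato}
\TT(P^2)\le\LL(P^2)-\Gamma(P)+2P\,(h-\TT\varphi+\LL\varphi).
\end{equation}

\begin{lemma}[Comparison]\label{l:comparison}
Assume that, for $t_1\le t<t_2$, the function $P$ vanishes for $|v|\ge R+2$, and that it vanishes at $t=t_1$. Assume that $\TT\varphi-\LL\varphi\ge1$ where $P>0$, and that for each $t<t_2$,
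\begin{equation}\label{e:flux}
\limsup_{y_0\to0^+}\int_{t_1}^t\int_{\{y=y_0\}}\int_{\R^d}(v\cdot n)P^2\le0.
\end{equation}
Then $P=0$.
\end{lemma}

\begin{proof}
We integrate \eqref{e:kato} over $\{y>y_0\}$, use the cancellation condition and let $y_0\to0$. This gives $\|P(t)\|_{L^2}^2\le\Lambda\int_{t_1}^t\|P\|_{L^2}^2$, and Gronwall's lemma applies.
\end{proof}

We also use the lemma when $\varphi$ is defined locally in $x$ and $P$ vanishes near the edge of that region, extending $P$ by zero.

\subsection{Outgoing and incoming points}

\begin{lemma}[Outgoing points]\label{l:outgoing}
Let $x_0\in\partial\Omega$ and $v_0\cdot n\le-\rho$, with $\rho\in(0,1]$. Regardless of the boundary condition, $\osc(z_0,\delta)\le C\rho^{-C}\delta^\alpha$.
\end{lemma}

\begin{proof}
We may assume $\delta\le c\rho$. For $z$ in the half ball, let $z^\tau=(t-\tau,x-\tau v,v)$. We have $y(x-\tau v)\ge\rho\tau/2$ for $0<\tau\le c\rho$. Hence, if $\tau\le c\rho^{\kappa+1}$ and $r^{1+2s}=\rho\tau/2$, the cylinder $Q_r(z^\tau)$ lies in the domain. As $z^{2\tau}\in Q_{2\tau^\kappa}(z^\tau)$ and $\kappa>1/(1+2s)$, the estimate \eqref{e:interior} gives
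\[ |f(z^{2\tau})-f(z^\tau)|\le C(\tau^\kappa/r)^{\alpha_0}\le C\rho^{-C}\tau^\alpha. \]
Summing over dyadic times, $|f(z)-f(z^\tau)|\le C\rho^{-C}\tau^\alpha$. For two points $z_1,z_2$ of the half ball, \eqref{e:interior2} gives $|f(z_1^\tau)-f(z_2^\tau)|\le C(\rho\tau)^{-C}\delta^\alpha$. We conclude by taking $\tau=c\rho^{\kappa+1}\delta^\beta$ with $\beta>0$ small.
\end{proof}

\begin{prop}[Non-grazing points]\label{p:away}
If $(x_0,v_0)\in\overline\Omega\times\R^d$ is at distance at least $\rho\in(0,1]$ from the grazing set, then $\osc(z_0,\delta)\le C\rho^{-C}\delta^\alpha$.
\end{prop}

\begin{proof}
Let first $x_0\in\partial\Omega$. By Lemma~\ref{l:outgoing} we may assume $v_0\cdot n\ge\rho$. Let $\ell=c\rho\delta^{1/3}$ and $a=(1-\iota)f(t_0,x_0,\RR_{x_0}v_0)+\iota\Theta(z_0)$. By the same lemma, the right hand side of \eqref{e:bc} differs from $a$ by at most $\omega=C\rho^{-C}\ell^\alpha$ when $|z-z_0|\le\ell$ and $t\le t_0$. Take a smooth $\chi$ with values in $[0,1]$, equal to $0$ in $B_{1/2}$ and to $1$ outside $B_1$, and set
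\[ \varphi(z)=a+\omega+2\chi\big((z-z_0)/\ell\big)+C\rho^{-1}\ell^{-2}y(x). \]
Then $P$ is supported in $\{|z-z_0|\le\ell\}$. In that set $\TT y=v\cdot n\ge\rho/2$, so $\TT\varphi-\LL\varphi\ge1$ if $C$ is large. By the boundary condition, $P\to0$ in $L^1$ on $\{y=y_0\}$ as $y_0\to0$. Lemma~\ref{l:comparison} gives $f\le\varphi$ for $t\le t_0$, and the same argument applies to $-f$. Thus $\osc(z_0,\delta)\le2\omega+C\rho^{-1}\ell^{-2}\delta$ if $\delta\le\ell/2$. The claim is trivial otherwise.

Now let $x_0\in\Omega$, and fix $\beta>0$ small. If $y(x_0)\ge\delta^\beta$, we use \eqref{e:interior2}. If $y(x_0)<\delta^\beta<\rho/2$, we use the boundary case, with radius $2\delta^\beta$, at the nearest boundary point. If $\delta^\beta\ge\rho/2$, there is nothing to prove.
\end{proof}

\section{Kinetic weights at a grazing point}\label{s:weights}

From here to the end of Section~\ref{ss:specular}, we take $\iota=0$. We fix a grazing point $z_0$ and translate time so that $t_0=0$. We first straighten the wall, then classify the resulting force, and finally build the weights which replace the kinetic distance.

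\subsection{Coordinates along a geodesic}

Let $m(t)$ be the geodesic of $\partial\Omega$ with $m(0)=x_0$ and $\dot m(0)=v_0$. It satisfies $\ddot m=G_0(t)\,n(m)$ for a smooth function $G_0$. Let $\mathbf e_1(t),\dots,\mathbf e_{d-1}(t)$ be a parallel orthonormal tangent frame along $m$, and let $\pi$ be the nearest point projection onto $\partial\Omega$. We set
\[ X=\Phi(t,x):=\Big(\big((\pi(x)-m(t))\cdot\mathbf e_i(t)\big)_{i<d},\ y(x)\Big),\qquad V=\Phi_t+D_x\Phi\,v. \]
For some $r_0>0$, these are coordinates in $\{|t|<r_0,\ |X|<r_0,\ V\in\R^d\}$, with bounds independent of $z_0$. The domain is $\{X_d>0\}$. Since $V_d=v\cdot n$ and $D_x\Phi\,n=e_d$, the reflection $\RR_x$ becomes $V_d\mapsto-V_d$. The map $v\mapsto V$ is affine, and its linear part is orthogonal at $X=0$. We have
\[ \TT=\partial_t+V\cdot\nabla_X+\mathbf B(t,X,V)\cdot\nabla_V,\qquad\mathbf B=\Phi_{tt}+2D_x\Phi_t\,v+D_x^2\Phi(v,v). \]
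Differentiating $\Phi(t,m(t))=0$ twice, we find $\mathbf B(t,0,0)=-G_0(t)e_d$.

\subsection{The three regimes}

In a time $|t|$, the diffusion changes velocities by about $|t|^\kappa$. The critical size of a force is thus $|t|^{\kappa-1}$. The function $G_0$ may change sign and vanish to any order. The next lemma finds a long range of scales in which it has a simple form. Let $\sigma_0=\kappa-\lceil\kappa\rceil+1\in(0,1]$, so that every integer $k<\kappa-1$ satisfies $k\le\kappa-1-\sigma_0$.

\begin{lemma}[Choice of scales]\label{l:regimes}
For every small $\delta>0$ there is $\eps\in[\delta,\delta^c]$ with the following property. Let
\[ \tau_0=\eps^{1/(4\kappa+4)},\qquad\tau_1=\tau_0^2. \]
There are functions $G:[-\tau_0,0]\to\R$ and $Z:[-\tau_0,0]\to\R^d$ such that, for $|X|,|V|<r_0$,
\begin{equation}\label{e:force}
\mathbf B=\ddot Z(t)-G(t)e_d+\mathbf b,\qquad|\mathbf b|\le C\big(|X-Z|+|V-\dot Z|+\eps\big),\qquad|\dv_V\mathbf b|\le C,
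\end{equation}
and one of the following holds.
\begin{itemize}
\item \textsc{(Flat)} $Z=0$ and $|G(t)|\le C|t|^{\kappa-1}$.
\item \textsc{(Gliding)} $Z=0$ and $G(t)=\eps+c_k|t|^k\vartheta(t)$. Here $k$ is an integer, $0\le k<\kappa-1$, $\tau_0^{\sigma_0/2}\le c_k\le C$, $\vartheta(0)=1$ and $|\vartheta'|\le C\tau_0^{-1/2}$.
\item \textsc{(Diffractive)} $G=0$, $|Z|+|\dot Z|\le C|t|$, $\dot Z_d\le0$ and $Z_d\ge c|t|^{\kappa+1-\sigma_0/2}$. The coordinates of $(x_0+tv_0,v_0)$ are within $C\eps$ of $(Z(t),\dot Z(t))$.
\end{itemize}
The diffractive case does not occur if $\Omega$ is convex or $s\ge1/2$.
\end{lemma}

\begin{proof}
For $t\le0$, write $G_0(t)=\sum_{0\le j<\kappa-1}c_j|t|^j+O(|t|^{\kappa-1})$. The sum is empty if $s\ge1/2$. Let $\delta_0=\delta$ and $\delta_{i+1}=\delta_i^{\sigma_0/(8\kappa+8)}$. For some $i\le\lceil\kappa\rceil$, the interval $(\delta_i,\delta_{i+1})$ contains no $|c_j|$. We take $\eps=\delta_i$. Each coefficient then satisfies either $|c_j|\le\eps$ or $|c_j|\ge\tau_0^{\sigma_0/2}$.

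If all of them are at most $\eps$, we are in the flat case with $G=G_0-\sum c_j|t|^j$. Otherwise, let $k$ be the first index with $|c_k|\ge\tau_0^{\sigma_0/2}$. By Taylor's formula,
\[ G_1:=G_0-\sum_{j<k}c_j|t|^j=c_k|t|^k\vartheta(t),\qquad\vartheta(0)=1,\quad|\vartheta'|\le C/|c_k|\le C\tau_0^{-1/2}. \]
In particular $|\vartheta-1|\le C\tau_0^{1/2}$. If $c_k>0$, we are in the gliding case.

If $c_k<0$, let $Z$ solve $\ddot Z=\mathbf B(t,Z,\dot Z)+(G_0-G_1)e_d$ with $Z(0)=\dot Z(0)=0$. Then $\ddot Z=|G_1|e_d+O(|Z|+|\dot Z|)$. Gronwall's lemma gives $|\dot Z|\le C|c_k||t|^{k+1}$, hence $\ddot Z_d\ge\frac12|c_k||t|^k$. The bounds on $Z$ follow, since $|c_k|\ge|t|^{\sigma_0/2}$. The tangent ray solves the same differential equation without the term $G_0-G_1=O(\eps)$, so it stays within $C\eps$. In particular it is inside $\Omega$ at time $-\tau_0$, which is impossible if $\Omega$ is convex.
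\end{proof}

In the gliding case we record that, for $0<|t|\le\tau\le\tau_0$,
\begin{equation}\label{e:G}
\eps\le G\le C,\qquad G'\le CG/\tau,\qquad\tfrac12G(t)\le G(-\tau)\le2(\tau/|t|)^kG(t).
\end{equation}

\subsection{The weights}

For $\tau\in[\tau_1,\tau_0]$, we define $W_\tau=(1+H_\tau)^{s/2}$ as follows. In the flat and diffractive cases,
\[ H_\tau=\nu^{-2}\big(|V-\dot Z|^2+\tau^{-2}|X-Z|^2\big),\qquad\nu=\tau^\kappa. \]
In the gliding case we add the potential energy:
\[ H_\tau=\nu^{-2}\big(|V|^2+2G(t)X_d+\tau^{-2}|X|^2\big),\qquad\nu=\nu(t)=\tau^\kappa\big(G(t)/G(-\tau)\big)^{1/2}. \]
Inequalities between $f$ and these weights are understood in $\{|X|<r_0,\ X_d>0,\ V\in\R^d\}$. The weighted oscillation at scale $\tau$ is
\begin{equation}\label{e:omega}
\omega(\tau)=\inf_{a\in\R}\ \sup_{-\tau\le t\le0}\frac{|f-a|}{W_\tau}\le1.
\end{equation}
We use two elementary properties. By \eqref{e:G} and $k<\kappa$,
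\begin{equation}\label{e:nested}
H_{L\tau}\le2L^{-\kappa}H_\tau\qquad\text{for }1\le L\le\tau_0/\tau.
\end{equation}
Also, $\delta\le\eps=\tau_1^{2\kappa+2}$ and $\nu^2\ge c\,\eps\tau^{2\kappa}$. Hence $H_{\tau_1}\le C$ in the half ball of radius $\delta$ at $z_0$, and
\begin{equation}\label{e:osc-omega}
\osc(z_0,\delta)\le C\omega(\tau_1).
\end{equation}

\begin{lemma}[Propagation of weighted bounds]\label{l:barrier}
There is $C_1\ge1$ such that the following holds for $\tau\in[\tau_1,\tau_0]$, $a\in\R$ and $\omega\ge0$. If $f-a\le\omega W_\tau$ at time $-\tau$, then
\[ f-a\le C_1(\omega+\tau^{1/2})W_\tau\qquad\text{for }-\tau\le t\le0. \]
\end{lemma}

\begin{proof}
We compute $\TT H_\tau$ for $|V|<r_0$, using \eqref{e:force}. The terms coming from $|X-Z|^2$ and from $\partial_t\nu^{-2}$ are bounded below by $-CH_\tau/\tau$. The term with $\mathbf b$ is bounded by $C(1+H_\tau)$, because $\eps\le C\nu$. In the flat case, the force $G$ contributes at most $C\tau^{-\kappa}|t|^{\kappa-1}H_\tau^{1/2}$ in absolute value. In the gliding case, $\nu^{-2}G$ is constant, and the contribution of the force cancels with $\TT(2\nu^{-2}GX_d)$.

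As a function of $V$, the weight has the form $(p+|V-\dot Z|^2/\nu^2)^{s/2}$ with $p\ge1$. Its second differences are at most $C\min(|\xi/\nu|^2,|\xi/\nu|^s)$, so $|\LL W_\tau|\le C\nu^{-2s}$. Altogether,
\[ \TT W_\tau-\LL W_\tau\ge-\Lambda_\tau(t)W_\tau,\qquad\Lambda_\tau(t)=C\big(\tau^{-1}+\tau^{-\kappa}|t|^{\kappa-1}+\nu(t)^{-2s}\big). \]
In the gliding case, $\nu^{-2s}\le C\tau^{-1}(\tau/|t|)^{ks}$ and $ks<1/2$. Thus $\int_{-\tau}^0\Lambda_\tau\le C$ in all cases. Let
\[ \varphi=a+(\omega+C\tau^{1/2})\exp\Big(2\int_{-\tau}^t\Lambda_\tau\Big)W_\tau. \]
Then $\TT\varphi-\LL\varphi\ge1$ for $|V|<r_0$ and $t<0$.

The infimum of $W_\tau$ at time $-\tau$ is one. So $a\ge-1-\omega$, and $f-a\le2+\omega$ everywhere. If $|X|\ge r_0/2$ or $|V|\ge r_0/2$, then $W_\tau\ge c\tau^{-1/2}$, and therefore $f\le\varphi$. Finally, since $\dot Z_d\le0$, we have $\varphi(t,x,v)\ge\varphi(t,x,\RR_xv)$ when $v\cdot n>0$. Together with the boundary condition, this gives \eqref{e:flux}. We conclude with Lemma~\ref{l:comparison}.
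\end{proof}

In the diffractive case, the interior estimate is now enough.

\begin{lemma}[Diffractive case]\label{l:diffractive}
In the diffractive case, $\omega(\tau_1)\le C\tau_0^\alpha$.
\end{lemma}

\begin{proof}
Let $\tau=\tau_1$, $z_*=(-\tau,x_0-\tau v_0,v_0)$ and $r=c\tau^{\kappa-\sigma_0/6}$. For $t\in[-\tau_0,-\tau]$ we have $y(x_0+tv_0)\ge Z_d(t)-C\eps\ge r^{1+2s}$. Also $\tau+r^{2s}\le\tau+\tau^{2/3}\le\tau_0$. Hence $Q_r(z_*)$ lies in the domain. A point at time $-\tau$ belongs to $Q_\varrho(z_*)$ with $\varrho=C\tau^\kappa(1+H_\tau)^{1/2}$. By \eqref{e:interior} if $\varrho\le r$, and by $|f|\le1$ otherwise,
\[ |f-f(z_*)|\le C(\varrho/r)^{\alpha_0}\le C\tau^{\alpha_0\sigma_0/6}W_\tau\qquad\text{at time }-\tau. \]
We apply Lemma~\ref{l:barrier} to $f$ and $-f$.
\end{proof}

\section{The rescaled equations}\label{s:rescaled}

We are left with the flat and gliding cases. For $\tau\in[\tau_1,\tau_0]$, set
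\[ A=1\quad\text{(flat)},\qquad A=\tau^{1-\kappa}G(-\tau)\ge\tfrac12\tau^{-\sigma_0/2}\quad\text{(gliding)},\qquad g(t)=A^{-1}\tau^{1-\kappa}G(\tau t). \]
From now on, $x=(\bar x,y)$ and $v=(\bar v,w)$ in $\R^{d-1}\times\R$ denote rescaled variables. We regard $f$ as a function of $(t,X,V)$. A \emph{rescaled solution at scale $\tau$} is a function
\begin{equation}\label{e:rescale}
u(t,x,v)=\omega^{-1}\Big(\pm f\big(\tau t,\ \tau^{\kappa+1}\bar x,\ \tau^{\kappa+1}y/A,\ \tau^\kappa v\big)-a\Big),
\end{equation}
with $a\in\R$ and $\omega\ge\tau$. It satisfies the specular condition on $\{y=0\}$ and
\begin{equation}\label{e:rescaled}
\TT_Au+\hat{\mathbf b}\cdot\nabla_vu=\hat\LL u+\hat h,\qquad\TT_A=\partial_t+\bar v\cdot\nabla_{\bar x}+A\big(w\,\partial_y-g(t)\,\partial_w\big).
\end{equation}

Fix a compact subset of $\{t<0,\ y\ge0\}$. The following facts hold there when $\tau/\tau_0$ is small. We have $|\hat h|\le\tau/\omega$ and $|\hat{\mathbf b}|+|\dv_v\hat{\mathbf b}|\le C\tau$. The kernel $\hat K$ of $\hat\LL$ is symmetric, bounded, non-degenerate and coercive in the sense of Definition~\ref{d:class}, with uniform constants, and
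\begin{equation}\label{e:cancel}
\Big|\int\hat\LL\varphi\dd v\Big|\le C\tau\|\varphi\|_{L^1}.
\end{equation}
In the flat case, $|g|\le C|t|^{\kappa-1}$. In the gliding case, $\eps/(c_k\tau^k)\le\tau$ and $\tau|\vartheta'|\le C\tau^{1/2}$, so that
\begin{equation}\label{e:g-limit}
g\to|t|^k\quad\text{in }C^1_{loc}(-\infty,0)\quad\text{and}\quad A\to\infty,\qquad\text{as }\tau/\tau_0\to0.
\end{equation}
The weight $W_\tau$ becomes $W=(1+H)^{s/2}$, where
\[ H=|v|^2+|x|^2\quad\text{(flat)},\qquad H=g^{-1}\big(|v|^2+2gy+|\bar x|^2+y^2/A^2\big)\quad\text{(gliding)}. \]
Since $(w\partial_y-g\partial_w)(w^2+2gy)=0$, the function $\TT_AW$ is locally bounded \emph{independently of $A$}.

\subsection{The energy estimate}

For $0<\sigma<1$, we write
\[ [F]_\sigma=\|F\|_{L^1}+\sup_{\mathbf h\ne0}|\mathbf h|^{-\sigma}\|F(\cdot+\mathbf h)-F\|_{L^1}. \]
If only some variables are translated, we list them, as in $[F]_{\sigma;v}$. Up to equivalence, this is the norm of a real interpolation space between $L^1$ and $W^{1,1}$, or $BV$, in those variables. It is therefore stable under multiplication by Lipschitz functions, bi-Lipschitz changes of those variables, and restriction to a half space or a slab. The constants are polynomial in the Lipschitz norms. For a test function we let $\|\psi\|_*=\sum_{i\le2}\|D_v^i\psi\|_{L^\infty}$.

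In the rest of this section, we fix an open interval $I\Subset(-\infty,0)$ and numbers $M\ge1$, $0<\eta\le1$. We consider a rescaled solution such that
\begin{equation}\label{e:one-sided}
u\le M+\eta W\qquad\text{for }t\in I.
\end{equation}
Constants may depend on $I,M,\eta$, and $\tau/\tau_0$ is small depending on them. Nothing depends on $A$. Given $\chi\in C_c^\infty(I)$ with values in $[0,1]$, we set
\[ P=(u-2\eta W)_+,\qquad F=\chi(t)P^2,\qquad J=(1+\|\chi'\|_{L^\infty})\,\big|\{P>0,\ t\in\operatorname{supp}\chi\}\big|. \]
For $t\in I$, the function $P$ is at most $M$ and is supported in the bounded set $\{W\le M/\eta\}$. We extend $F$ by zero to $\{y<0\}$.

\begin{lemma}[Energy]\label{l:energy}
We have $\int\chi\,\Gamma(P)\le CJ$ and $[F]_{s;v}\le CJ$. Moreover,
\begin{equation}\label{e:transport}
\Big|\int F\,\TT_A\psi\Big|\le CJ\|\psi\|_*
\end{equation}
for every $\psi\in C^1(\{t\in I,\ y\ge0\})$ which is even in $w$ on $\{y=0\}$.
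\end{lemma}

\begin{proof}
By \eqref{e:kato} and the bound on $\TT_AW$,
\begin{equation}\label{e:defect}
(\TT_A+\hat{\mathbf b}\cdot\nabla_v)F=\chi\hat\LL(P^2)-\chi\Gamma(P)-\mathfrak m+\mathfrak s,\qquad\mathfrak m\ge0,\quad\|\mathfrak s\|_{L^1}\le CJ.
\end{equation}
Integrating over $\{y>y_0\}$ and using \eqref{e:cancel},
\begin{equation}\label{e:energy}
\int_{\{y>y_0\}}\big(\chi\Gamma(P)+\mathfrak m\big)\le CJ+A\int_{\{y=y_0\}}wF.
\end{equation}
The last term tends to zero with $y_0$, by the boundary condition and because $W$ is even in $w$. This proves the first bound. The second follows from coercivity and $\|P^2(\cdot+\xi)-P^2\|_{L^1_v}\le C|\xi|^s\|P\|_{L^2_v}\|P\|_{\dot H^s_v}$.

For \eqref{e:transport}, we multiply \eqref{e:defect} by $\psi$ and integrate. The boundary term vanishes again, and only the term with $\hat\LL(P^2)$ needs an argument. With primes denoting values at $v'$,
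\[ \int\psi\hat\LL(P^2)\dd v=\int\hat\LL(\psi P^2)\dd v-\int P^2\hat\LL\psi\dd v-\iint(P'+P)(P'-P)(\psi'-\psi)\hat K\dd v'\dd v. \]
By \eqref{e:cancel}, the Cauchy--Schwarz inequality and the two upper bounds on the kernel, this is at most $C\|\psi\|_*\int(P^2+\Gamma(P))\dd v$ in absolute value.
\end{proof}

\subsection{An averaging lemma}

\begin{lemma}[Transfer of regularity in $L^1$]\label{l:averaging}
Let $\mathbb X$ be $\R^d$, or the product of $\R^{d-1}$ with a circle of any length. Let $U\in L^1$ have compact support in $\R\times\mathbb X\times B_N$, with $N\ge1$. Assume that $[U]_{\beta;v}\le1$ for some $\beta\in(0,1)$, and that $|\int U\,\TT\psi|\le\|\psi\|_*$ for all smooth $\psi$, where $\TT=\partial_t+v\cdot\nabla_x$. Then $[U]_\sigma\le CN$, with $\sigma$ and $C$ depending only on $d$ and $\beta$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Schwartz function on $\R^{2d}$ with Fourier transform $\exp(-\int_0^1|p_2+\theta p_1|^4\dd\theta)$. For $0<\ell\le1$, set
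\[ S_\ell\psi(t,x,v)=\iint\psi\big(t+\ell,\ x+\ell v+\ell^{5/4}x',\ v+\ell^{1/4}v'\big)\mathcal G(x',v')\dd x'\dd v'. \]
One checks on plane waves that $\partial_\ell S_\ell\psi=(\TT-\Delta_v^2)S_\ell\psi$. If $|\psi|\le1$, moving derivatives onto $\mathcal G$ gives
\[ |D_v^iS_\ell\psi|\le C\ell^{-i/4},\qquad|S_\ell\nabla_{x,v}\psi|\le C\ell^{-5/4}. \]
Mollifying in $v$ at scale $\ell^{1/4}$, we split $U=U_1+U_2$ with $\|U_1\|_{L^1}\le C\ell^{\beta/4}$ and $\|\nabla_vU_2\|_{L^1}\le C\ell^{(\beta-1)/4}$. Therefore
\[ \Big|\frac{\mathrm d}{\mathrm d\ell}\int U\,S_\ell\psi\Big|\le C\ell^{-1/2}+C\ell^{\beta/4-1}. \]
By duality, $\|S_\ell^*U-U\|_{L^1}\le C\ell^{\beta/4}$ and $\|\nabla_{x,v}S_\ell^*U\|_{L^1}\le C\ell^{-5/4}$. Optimizing in $\ell$ gives $[U]_{\sigma;x,v}\le C$. Finally, the mollification of $U$ in $(x,v)$ at scale $\ell$ is within $C\ell^\sigma$ of $U$ in $L^1$. By hypothesis, its time derivative is a measure of mass at most $C(\ell^{-2}+N\ell^{-1})$. Optimizing once more gives the regularity in time.
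\end{proof}

\subsection{Uniform regularity}

In the gliding case, the orbits of $w\partial_y-g\partial_w$ are described by
\[ \rho=(w^2+2gy)^{1/2},\qquad\theta=w/\rho\in[-1,1],\qquad\dd y\dd w=g^{-1}\rho^2\dd\rho\dd\theta. \]
The reflection identifies $\theta=-1$ with $\theta=1$, so we view $\theta$ as a point of $\R/2\mathbb Z$. Let $\Pi$ denote the average in $\theta$. It is a contraction in $L^1$.

\begin{prop}[Regularity independent of the force]\label{p:uniform}
We have $[F]_\sigma\le CJ$. In the gliding case, we also have $\|F-\Pi F\|_{L^1}\le CJA^{-\sigma}$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{l:averaging} twice, in two different sets of variables.
\medskip

\noindent\textsc{Step 1: regularity in $(y,v)$.} Extend $F$ to $\tilde F$ by the symmetry $(y,w)\mapsto(-y,-w)$. For any smooth $\psi$, the function $\psi(y,w)+\psi(-y,-w)$ is admissible in \eqref{e:transport}. Dividing by $A$, and bounding the term $g\partial_w$ by means of $\|F\|_{L^1}\le CJ$, we get
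\[ \Big|\int\tilde F\,\big(A^{-1}(\partial_t+\bar v\cdot\nabla_{\bar x})+w\partial_y\big)\psi\Big|\le CJ\|\psi\|_*. \]
This is the free transport operator in the variables $(At,A\bar x,y,v)$. Lemma~\ref{l:averaging} gives $[F]_{\sigma;y,v}\le CJ$. When $A=1$ it gives $[F]_\sigma\le CJ$, which settles the flat case.
\medskip

\noindent\textsc{Step 2: the angle as a position.} In the gliding case, let $q=-g/\rho$. The field $w\partial_y-g\partial_w$ annihilates $q$ and sends $\theta$ to $q$. In the variables $(t,\bar x,\theta,\bar v,q)$,
\[ \TT_A=\partial_t+\bar v\cdot\nabla_{\bar x}+Aq\,\partial_\theta+\theta_t\,\partial_\theta+q_t\,\partial_q, \]
where $\theta_t$ and $q_t$ are the time derivatives at fixed $(y,w)$. For $N\ge1$, let $\zeta_N=\zeta(N\rho)$, where $\zeta$ is a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $F_N$ be the density of the measure $\zeta_NF$ in the new variables. On its support, the derivatives of the change of variables and of its inverse that we use are bounded by $CN^C$, and $|q|\le CN$. Step 1 thus gives $[F_N]_{\sigma;\theta,\bar v,q}\le CN^CJ$.

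If $\psi$ is smooth and periodic in $\theta$, then $\zeta_N\psi$ is admissible in \eqref{e:transport}. Since $\TT_A\zeta_N=\partial_t\zeta_N$, we obtain
\[ \Big|\int F_N\,(\partial_t+\bar v\cdot\nabla_{\bar x}+Aq\,\partial_\theta)\psi\Big|\le CN^CJ\sum_{i\le2}\|D^i_{\theta,\bar v,q}\psi\|_{L^\infty}. \]
We mollify $F_N$ in $\theta$ at scale $\ell\le1$. This changes it by at most $CN^CJ\ell^\sigma$ in $L^1$, and commutes with the operator on the left. After division by $CN^CJ\ell^{-2}$, the mollified function satisfies the hypotheses of Lemma~\ref{l:averaging}, with position $(\bar x,\theta/A)$ and velocity $(\bar v,q)$. Optimizing in $\ell$,
\[ \|F_N(\cdot+\mathbf h)-F_N\|_{L^1}\le CN^CJ\big(|\mathbf h_t|+|\mathbf h_{\bar x}|+|\mathbf h_\theta|/A+|\mathbf h_{\bar v}|+|\mathbf h_q|\big)^\sigma. \]
Back in the original variables, this implies
\[ [\zeta_NF]_\sigma\le CN^CJ,\qquad\|\zeta_NF-\Pi(\zeta_NF)\|_{L^1}\le CN^CJA^{-\sigma}. \]
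The remainder $(1-\zeta_N)F$ is supported in $\{|w|\le2/N\}$. Comparing $F$ with its mollification in $w$ at scale $N^{-1/2}$, we see that the remainder has $L^1$ norm at most $CJN^{-s/2}$. We conclude by choosing $N$ to be a small power of $1/|\mathbf h|$ for the first claim, and of $A$ for the second.
\end{proof}

\begin{lemma}[From measure to pointwise bounds]\label{l:degiorgi}
Let $I'\Subset I$ be an open interval. There is $\mu=\mu(I,I',M,\eta)>0$ with the following property. If $\tau/\tau_0\le\mu$, \eqref{e:one-sided} holds, and
\[ \big|\{u>0,\ t\in I,\ W\le M/\eta\}\big|\le\mu, \]
then $u\le3\eta W$ for $t\in I'$.
\end{lemma}

\begin{proof}
Take intervals $I=I_0\supset I_1\supset\dots\supset I'$ and cut-offs $\chi_i\in C_c^\infty(I_i)$, equal to one on $I_{i+1}$, with $|\chi_i'|\le C2^i$. Let $P_i$ and $F_i$ correspond to $\chi_i$ and to the rescaled solution $u-\eta(1-2^{-i})$. Let $\mu_i=|\{P_i>0,\ t\in I_i\}|$. By Proposition~\ref{p:uniform} and the Sobolev embedding, $\|F_i\|_{L^p}\le C2^i\mu_i$ for some $p>1$. Since $F_i\ge\eta^24^{-i-1}$ on a set of measure $\mu_{i+1}$, we get $\mu_{i+1}\le(C8^i\mu_i)^p$. Hence $\mu_i\to0$ if $\mu$ is small, and $u\le\eta+2\eta W$ for $t\in I'$.
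\end{proof}

\section{Liouville theorems}\label{s:liouville}

This section deals with the two limit equations. Here $\LL_\infty$ is the translation invariant operator associated with an even nonnegative measure $K_\infty$ on $\R^d\setminus\{0\}$ such that
\begin{equation}\label{e:Kinfty}
c\,r^{2-2s}\le\int_{B_r}(\xi\cdot e)^2K_\infty(\mathrm d\xi)\le Cr^{2-2s}\qquad\text{for all }r>0,\ |e|=1.
\end{equation}
Its symbol $\int(1-\cos\xi\cdot p)K_\infty(\mathrm d\xi)$ is then comparable to $|p|^{2s}$.

\subsection{The averaged equation}

For functions of $(\bar v,\zeta)\in\R^{d-1}\times\R^3$, we define
\begin{equation}\label{e:Lbar}
\overline\LL\psi(\bar v,\zeta)=\frac1{4\pi}\int_{\mathbb S^2}\PV\int\big(\psi(\bar v+\bar\xi,\zeta+\xi_de)-\psi(\bar v,\zeta)\big)K_\infty(\mathrm d\xi)\dd e.
\end{equation}
The symbol $\Sigma$ of $-\overline\LL$ is an average of the previous one, so $\Sigma(p)\approx|p|^{2s}$ in $\R^{d+2}$.

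\begin{thm}[Liouville, gliding case]\label{t:liouville-gliding}
Let $0\le k<\kappa$. Every bounded distributional solution of
\begin{equation}\label{e:averaged}
U_t+\bar v\cdot\nabla_{\bar x}U+\frac k{3t}\,\zeta\cdot\nabla_\zeta U=\overline\LL U\qquad\text{in }(-\infty,0)\times\R^{d-1}\times\R^{d-1}\times\R^3
\end{equation}
is constant.
\end{thm}

\begin{proof}
Fix $t<0$ and $L\ge2|t|$. The flow of the first order part, from time $t$ back to time $-L$, is the linear map
\[ \mathcal F(\bar x,\bar v,\zeta)=\big(\bar x-(t+L)\bar v,\ \bar v,\ (L/|t|)^{k/3}\zeta\big). \]
Along this flow, \eqref{e:averaged} becomes a translation invariant equation with a time dependent kernel and no drift. Its bounded solutions are determined by their initial values, by mollification and the maximum principle. Hence $U(t,\cdot)=(U(-L,\cdot)*\mu_L)\circ\mathcal F$, where $\mu_L$ is the probability measure with
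\[ -\log\hat\mu_L(p_0,p_1,p_2)=\int_{-L}^t\Sigma\big(p_1-(t'+L)p_0,\ (L/|t'|)^{k/3}p_2\big)\dd t'. \]
We divide $\bar x$ by $L^{\kappa+1}$ and $(\bar v,\zeta)$ by $L^\kappa$. For the rescaled measure, the right hand side is comparable to
\[ \int_{|t|/L}^1\big(|p_1-(1-\theta)p_0|+\theta^{-k/3}|p_2|\big)^{2s}\dd\theta\approx|p|^{2s}, \]
uniformly in $L$, because $2sk<1$. The rescaled measures are therefore tight and have uniformly Lipschitz densities. They form a precompact set in $L^1$, on which translations are uniformly continuous. After the same rescaling, the image under $\mathcal F$ of a fixed vector is $O(L^{k/3-\kappa})$, which tends to zero. So $U(t,\cdot)$ takes the same value at any two points. By the equation, $U$ is also constant in time.
\end{proof}

\subsection{The equation in a half space}

We now consider
\begin{equation}\label{e:half}
u_t+v\cdot\nabla_xu-g(t)\,\partial_wu=\LL_\infty u\quad\text{in }\{t<0,\ y>0\},\qquad|g(t)|\le C|t|^{\kappa-1}.
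\end{equation}
This class of equations is invariant under the dilations $u_L(t,x,v)=u(Lt,L^{\kappa+1}x,L^\kappa v)$. The boundary condition will enter through the following property only. We say that $S=\esssup u$ is \emph{persistent} if there are a bounded set $D\subset\{-2<t<-1/2,\ y>0\}$ and $\mu>0$ such that, for every $\varrho>0$,
\[ |\{u_L>S-\varrho\}\cap D|\ge\mu\qquad\text{for all large }L. \]

\begin{thm}[Liouville, flat case]\label{t:liouville-flat}
Let $u$ be a bounded distributional solution of \eqref{e:half}. If its supremum $S$ is persistent, then $u_L\to S$ locally uniformly in $\{t<-2,\ y>0\}$ as $L\to\infty$. In particular, if the suprema of $u$ and $-u$ are both persistent, then $u$ is constant.
\end{thm}

\begin{proof}
In a frame with acceleration $-g(t)e_d$ the force disappears. The H\"older estimate and the weak Harnack inequality \cite[Theorems 1.5 and 1.6]{ISwhi} then apply away from the wall. (As in \cite[Section 3.6]{ISschauder}, one first mollifies the solution. One can then replace $K_\infty$ by its average over linear maps close to the identity, which is a function, at the cost of an arbitrarily small source term.) The weak Harnack inequality states that a nonnegative solution in $(-1,0]\times B_{R_1^{1+2s}}\times B_{R_1}$ satisfies $\|U\|_{L^{p_0}(Q^-)}\le C\inf_{Q_{r_1}}U$. Here $Q^-=(-1,-1+r_1^{2s}]\times B_{r_1^{1+2s}}\times B_{r_1}$, and $p_0,r_1,R_1$ are suitable positive constants.

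By the H\"older estimate, every sequence $L\to\infty$ has a subsequence along which $S-u_L$ converges locally uniformly in $\{t<0,\ y>0\}$ to some $U\ge0$. Taking weak limits of the forces and the kernels, we see that $U$ solves an equation of the form \eqref{e:half}, for which we keep the same notation. By persistence, $U$ vanishes at a point with $t\ge-2$ and $y>0$.

Let $(t_1,x_1,v_1)$ be any zero of $U$. We apply the weak Harnack inequality at all small scales and iterate. This shows that $U$ vanishes near each earlier point of the characteristic through that zero, as long as the characteristic stays in $\{y>0\}$. If $U=0$ in an open set $O\times O'\subset\R^{1+d}\times\R^d$, the equation forces $U=0$ in $O\times(O'+\operatorname{supp}K_\infty)$. The support of $K_\infty$ generates a dense subgroup of $\R^d$. Otherwise its part near the origin would lie in a hyperplane, against \eqref{e:Kinfty}. So $U=0$ in $O\times\R^d$, and by continuity $U(t_1,x_1,\cdot)\equiv0$.

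Zeros thus propagate backwards along characteristics, with arbitrary changes of velocity. Such broken characteristics join $(t_1,x_1)$ to any $(t_2,x_2)$ with $t_2<t_1$ without leaving $\{y>0\}$, as we see by subdividing the segment between the two points. Hence $U=0$ for $t<-2$.
\end{proof}

\section{Blowup argument}\label{s:blowup}

We now show that the weighted oscillation decays like a power of the scale. We treat specular reflection first, and then describe the changes for $\iota>0$.

\subsection{Specular reflection}\label{ss:specular}

\begin{prop}[Decay by blowup]\label{p:blowup}
In the flat and gliding cases, $\omega(\tau)\le C(\tau/\tau_0)^\alpha$ for all $\tau\in[\tau_1,\tau_0]$.
\end{prop}

\begin{proof}
Suppose that, for every $j$, the estimate fails with $C=j$ and $\alpha=1/j$. The solution, the kernel, the grazing point and $\delta$ may all depend on $j$, and we mostly omit this from the notation. We may assume that the regime and the integer $k$ do not depend on $j$. Choose $\tau_j$ which maximizes $(\tau/\tau_0)^{-1/j}\omega(\tau)$ over $[\tau_1,\tau_0]$ up to a factor two, and let $\omega_j=\omega(\tau_j)$. Since $1\ge\omega_j\ge\frac j2(\tau_j/\tau_0)^{1/j}$,
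\begin{equation}\label{e:worst}
\tau_j/\tau_0\to0,\qquad\omega_j\ge\tau_j^{1/j},\qquad\omega(L\tau_j)\le2L^{1/j}\omega_j\quad\text{for }1\le L\le\tau_0/\tau_j.
\end{equation}
Let $a_j$ attain the infimum in \eqref{e:omega} at scale $\tau_j$. Let $u_j$ be the rescaled solution \eqref{e:rescale} with parameters $\tau_j,a_j,\omega_j$ and the plus sign. Its source term tends to zero.
\medskip

\noindent\textsc{Step 1: growth.} Fix $L\ge1$. For large $j$, there is $a$ such that $|f-a|\le3\omega_jW_{L\tau_j}$ for $-L\tau_j\le t\le0$. Both weights equal one at $z_0$, so $|a-a_j|\le4\omega_j$. By \eqref{e:nested}, we get $|u_j|\le7+CL^{-1/4}W$ for $-L\le t\le0$. Therefore, for every $\eta>0$ and every bounded time interval,
\begin{equation}\label{e:growth}
|u_j|\le7+\eta W\qquad\text{for large }j.
\end{equation}

\noindent\textsc{Step 2: compactness.} Given a compact subset of $\{t<0,\ y\ge0\}$, we choose $M$ so large that $P_j=(u_j+M-2W)_+$ is positive on it. By Proposition~\ref{p:uniform}, the functions $\chi P_j^2$ are precompact in $L^1$. The weights converge locally uniformly. So a subsequence of $u_j$ converges in $L^1_{loc}(\{t<0,\ y\ge0\})$ to some $u$, and $|u|\le7$ by \eqref{e:growth}. By Lemma~\ref{l:energy},
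\begin{equation}\label{e:local-energy}
\int_{|\xi|<1}|u_j(v+\xi)-u_j(v)|^2\hat K_j(v,v+\xi)\dd\xi\quad\text{is bounded in }L^1_{loc}(\{t<0,\ y\ge0\}).
\end{equation}
In the gliding case $A_j\to\infty$, and the limit weight depends on $(y,w)$ through $\rho=(w^2+2|t|^ky)^{1/2}$ only. The second part of Proposition~\ref{p:uniform} shows that the same is true for $u$.

Let $S=\esssup u$. Applying Lemma~\ref{l:degiorgi} to $u_j-S-\eta$, we find that, for every $\eta>0$ and on every compact interval of negative times,
\begin{equation}\label{e:upper}
u_j\le S+4\eta W\qquad\text{for large }j.
\end{equation}

\noindent\textsc{Step 3: the limit of the integral term.} We freeze the original kernel at an interior point within distance $\tau_j$ of $z_0$, and express it in the rescaled variables. This gives an even kernel which is independent of $v$, and which depends on $(t,x)$ only through the matrix $D_x\Phi$. Along a subsequence, this matrix converges locally uniformly to a constant orthogonal matrix. As in \cite[Section 3.2]{ISschauder}, the frozen kernels then converge weakly-$*$, along a further subsequence, to a measure $K_\infty$ satisfying \eqref{e:Kinfty}.

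Let $\psi_j$ be $C^1$ test functions, even in $w$ on $\{y=0\}$ and supported in a fixed compact subset of $\{t<0,\ y\ge0\}$. Assume that they converge uniformly to $\psi$, together with all their derivatives in $v$. We claim that
\begin{equation}\label{e:weak}
\lim_j\int u_j\,\TT_{A_j}\psi_j=-\int u\,\LL_\infty\psi.
\end{equation}
We test \eqref{e:rescaled} with $\psi_j$. There is no boundary term, and the terms with $\hat{\mathbf b}$ and $\hat h$ tend to zero. For the remaining one, we write
\[ \int\psi_j\hat\LL_ju_j\dd v=\int\hat\LL_j(\psi_ju_j)\dd v-\PV\iint u_j(v+\xi)\big(\psi_j(v+\xi)-\psi_j(v)\big)\hat K_j(v,v+\xi)\dd\xi\dd v, \]
and integrate in $(t,x)$. The first term is $O(\tau_j)$ by \eqref{e:cancel}. In the second, the region $|\xi|<r$ contributes $O(r^{1-s})$, by symmetry and \eqref{e:local-energy}. The region $|\xi|>1/r$ contributes $O(r^s)$, by \eqref{e:growth} and the two upper bounds. So we may insert a continuous even cut-off $\chi_r(\xi)$ supported in an annulus. By Assumption~\ref{a:cont}, we may then replace $\hat K_j$ by the frozen kernel, with an error that tends to zero. After the change of variables $v\mapsto v-\xi$, the second term, with its sign, converges to
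\[ \int u(v)\int\big(\psi(v+\xi)-\psi(v)\big)\chi_r(\xi)K_\infty(\mathrm d\xi). \]
Letting $r\to0$ proves \eqref{e:weak}.
\medskip

\noindent\textsc{Step 4: $u$ is constant in the gliding case.} We take $\psi_j=\Psi(t,\bar x,\bar v,w^2+2g_jy)$, where $\Psi(t,\bar x,\bar v,E)$ is smooth and compactly supported in $\{t<0\}$. The terms of size $A_j$ cancel. With $g=|t|^k$, \eqref{e:g-limit} and \eqref{e:weak} give
\[ \int u\,\big(\Psi_t+\bar v\cdot\nabla_{\bar x}\Psi+2g'y\,\Psi_E+\LL_\infty\psi\big)=0. \]
We lift $(y,w)$ to $\zeta=(\zeta_1,\zeta_2,w)\in\R^3$, with $\zeta_1^2+\zeta_2^2=2gy$. Then $|\zeta|=\rho$, and the measure $\dd y\dd w$ corresponds to $(2\pi g)^{-1}\dd\zeta$. The function $u$ becomes a function $U$ which is radial in $\zeta$. We can thus replace the factor in parentheses by its spherical mean.

The spherical mean of $2g'y\Psi_E$ is $\frac{2g'}{3g}|\zeta|^2\Psi_E=\frac{g'}{3g}\zeta\cdot\nabla_\zeta\psi$. Since $\psi$ is radial, the spherical mean of $\LL_\infty\psi$ is the function $\overline\LL\psi$ of \eqref{e:Lbar}. We obtain
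\[ \int g^{-1}U\,\Big(\psi_t+\bar v\cdot\nabla_{\bar x}\psi+\frac{g'}{3g}\,\zeta\cdot\nabla_\zeta\psi+\overline\LL\psi\Big)\dd\zeta\dd\bar v\dd\bar x\dd t=0 \]
for all radial test functions. By rotation invariance it holds for all test functions. The divergence of the drift is $g'/g$, which cancels the time derivative of $g^{-1}$. As $g'/g=k/t$, the function $U$ solves \eqref{e:averaged}. By Theorem~\ref{t:liouville-gliding}, it is constant.
\medskip

\noindent\textsc{Step 5: $u$ is constant in the flat case.} Along a subsequence, $g_j$ converges weakly-$*$ in $L^\infty_{loc}(-\infty,0)$, and \eqref{e:weak} shows that $u$ solves \eqref{e:half}. By Theorem~\ref{t:liouville-flat}, it is enough to prove that $S$ is persistent, since the same argument applies to $-u$.

Let $\eta=1/(10C_1)$, $I=(-2,-1/2)$ and $D=\{t\in I,\ y>0,\ W\le1/\eta\}$. Let $\mu$ be given by Lemma~\ref{l:degiorgi}, with $M=1$ and an interval $I'$ containing $-1$. For $\varrho>0$, set
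\[ \tilde u_j=(u_j-S+\varrho)/\varrho,\qquad\tilde u=(u-S+\varrho)/\varrho. \]
Suppose that $|\{\tilde u_L>0\}\cap D|<\mu$ for some $L\ge1$. For large $j$, the function $(\tilde u_j)_L$ is a rescaled solution at scale $L\tau_j$. It is at most $1+\eta W$ for $t\in I$, by \eqref{e:upper}, and $|\{(\tilde u_j)_L>\eta\}\cap D|\le\mu$. Lemma~\ref{l:degiorgi} gives $(\tilde u_j)_L\le4\eta W$ at $t=-1$. By Lemma~\ref{l:barrier} and \eqref{e:worst},
\[ (\tilde u_j)_L\le C_1\Big(4\eta+\frac{(L\tau_j)^{1/2}}{\varrho\,\omega_j}\Big)W\le\frac W2\qquad\text{for }-1\le t\le0\text{ and large }j. \]
Hence $\tilde u\le\frac12(1+L^{-2\kappa}H)^{s/2}$ almost everywhere in $\{t>-L\}$. Since $\esssup\tilde u=1$, this cannot happen for arbitrarily large $L$. So $S$ is persistent.
\medskip

\noindent\textsc{Step 6: contradiction.} In both cases $u\equiv S$. We use \eqref{e:upper}, and its analogue for $-u_j$, with $\eta=1/(10C_1)$. This gives $|u_j-S|\le4\eta W$ at $t=-1$. Lemma~\ref{l:barrier} then yields
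\[ \omega_j\le C_1\big(4\eta\,\omega_j+\tau_j^{1/2}\big)=\tfrac25\,\omega_j+C_1\tau_j^{1/2}, \]
which contradicts \eqref{e:worst} for large $j$.
\end{proof}

\subsection{Maxwell reflection}\label{ss:maxwell}

Let $\iota>0$. By \eqref{e:cases} and Lemma~\ref{l:regimes}, only the flat and gliding cases occur, so the weights are even in the normal velocity. After subtracting a constant and renormalizing, we may assume $\Theta(z_0)=0$.

\begin{prop}[Decay for $\iota>0$]\label{p:maxwell}
The conclusion of Proposition~\ref{p:blowup} holds for $\iota>0$, even with the infimum in \eqref{e:omega} replaced by the choice $a=0$.
\end{prop}

\begin{proof}
We go through the places where the boundary condition was used. Since $\Theta$ is H\"older continuous, there is $\beta\in(0,1/2]$ such that
\begin{equation}\label{e:Theta}
|\Theta|\le C_L\tau^\beta W_\tau\qquad\text{for }|t|\le L\tau\le\tau_0,\ |V|<r_0.
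\end{equation}
If $\varphi$ is even in the normal velocity and $\varphi\ge\Theta$, then \eqref{e:bc} implies that $P=(f-\varphi)_+$ satisfies
\begin{equation}\label{e:loss}
P(v)\le(1-\iota)P(\RR_xv)+o(1)\qquad\text{for }v\cdot n>0,
\end{equation}
where the error tends to zero in $L^1_{loc}$ at the wall. Thus Lemma~\ref{l:barrier} holds for $a\ge0$, with $\tau^\beta$ in place of $\tau^{1/2}$.

In Lemma~\ref{l:energy}, assume that the boundary datum of $u$ is at most $2\eta W$. By \eqref{e:loss}, the last term in \eqref{e:energy} is at most $-\frac\iota2A\int_{\{y=y_0\}}|w|F+o(1)$. The first two bounds of the lemma remain valid, and $A\int_{\{y=y_0\}}|w|F\le CJ+o(1)$. Hence \eqref{e:transport} holds for \emph{all} test functions. Proposition~\ref{p:uniform} and Lemma~\ref{l:degiorgi} follow under the same assumption on the datum.

We now repeat the blowup with $a_j=0$. Step 1 is unchanged. By \eqref{e:Theta} and \eqref{e:worst}, the boundary datum of $u_j$ is $o(1)W$. The lemmas therefore apply to fixed positive multiples of $\pm u_j-a$ with $a\ge0$. If $u_j\to0$ in $L^1_{loc}$, then \eqref{e:upper} holds for $\pm u_j$ with $S=0$, and Step 6 gives a contradiction. It remains to prove this convergence.

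In the gliding case, we take a test function in \eqref{e:transport} which equals $w$ on the support of $F$. This gives $A\int gF\le CJ$. So $(\pm u_j-2\eta W)_+\to0$ in $L^2_{loc}$ for every $\eta$, and $u_j\to0$.

In the flat case $A=1$, so the boundary terms in Lemma~\ref{l:energy} are bounded whatever the datum is. The lemma holds with a constant in place of $J$. This suffices for the compactness in Step 2 and for \eqref{e:local-energy}. Step 3 then gives
\begin{equation}\label{e:weak-maxwell}
\int u\,(\partial_t+v\cdot\nabla_x-g\,\partial_w+\LL_\infty)\psi=0
\end{equation}
for test functions with $\psi(\bar v,-w)=(1-\iota)\psi(\bar v,w)$ on $\{y=0,\ w>0\}$. Indeed, for such $\psi$ the boundary term involves only the datum of $u_j$. This class of test functions is invariant under dilations.

Suppose $S=\esssup u>0$. The bound \eqref{e:upper} holds, and Step 5 with $\varrho<S$ shows that $S$ is persistent. By Theorem~\ref{t:liouville-flat}, $u_L\to S$ for $t<-2$. We write \eqref{e:weak-maxwell} for $u_L$, with $\psi$ supported in $\{t<-2\}$, and let $L\to\infty$. We get
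\[ 0=S\int_{\{y=0\}}w\,\psi=S\,\iota\int_{\{y=0,\ w>0\}}w\,\psi, \]
which fails for a suitable $\psi\ge0$. So $u\le0$, and in the same way $u\ge0$.
\end{proof}

\subsection{Proofs of the main theorems}

We return to the original variables.

\begin{proof}[Proof of Theorem~\ref{t:linear}]
Let $z_0$ be a grazing point and let $\delta$ be small. Recall that $\tau_1/\tau_0=\tau_0\le\delta^c$. Lemma~\ref{l:diffractive} and Propositions~\ref{p:blowup} and~\ref{p:maxwell} give $\omega(\tau_1)\le C\tau_0^\alpha$. By \eqref{e:osc-omega}, $\osc(z_0,\delta)\le C\delta^\alpha$.

Let now $z$ be a point at distance $\rho$ from the grazing set, and fix $\beta>0$ small. If $\rho\le\delta^\beta$, we use the previous bound, with radius $2\delta^\beta$, at the nearest grazing point with the same time. Otherwise we use Proposition~\ref{p:away}. In both cases $\osc(z,\delta)\le C\delta^\alpha$. Applying this at the later of two given points, we obtain the H\"older estimate.
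\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:boltzmann}]
We recall some facts from \cite[Section 3]{ISwhi}. After the usual modification of $b$ for $\cos\theta<0$, which does not change $Q(f,f)$, we have $Q(f,\varphi)=\LL\varphi+c_b(f*_v|\cdot|^\gamma)\varphi$. The kernel of $\LL$ is
\begin{equation}\label{e:Kf}
K(v,v+\xi)=|\xi|^{-d-2s}\int_{p\perp\xi}f(v+p)\,|p|^{\gamma+2s+1}\mathcal A(|\xi|,|p|)\dd p,\qquad\mathcal A\approx1.
\end{equation}
It is symmetric in $\xi$. Under our hypotheses, which also bound the entropy, it satisfies the upper bounds, the non-degeneracy, the coercivity and the two conditions on $K^a$ in Definition~\ref{d:class}. The remaining cancellation condition follows from $\int Q(f,\varphi)\dd v=0$. Thus $f$ solves \eqref{e:main} with an admissible kernel and $|h|\le C(1+|v|)$. We must verify the hypotheses on $\Theta$ and on the continuity of $K$, for times bounded away from zero.
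\medskip

\noindent\textsc{Step 1: the boundary datum.} This step is needed only if $\iota>0$, in which case $\gamma+2s\in[0,2)$. By \cite[Theorem 5.1]{ISglobal}, near each large velocity $v_0$ there is a change of variables, whose distortion is a power of $|v_0|$, after which the kernel satisfies the hypotheses of the interior estimate uniformly in $v_0$. So \eqref{e:interior} holds with $\alpha_0$ independent of $R$ and a constant $CR^C$. The proof of Lemma~\ref{l:outgoing} preserves this type of dependence.

We compare the integrals in \eqref{e:diffuse} at two points $(t,x)$ at distance $\delta$. The velocities $|v_*|>R$ contribute at most $2E_0/R$, by Fatou's lemma. Those with $|v_*|\le R$ and $|v_*\cdot n|\le\rho$ contribute at most $C\rho R^d$, if $\rho\ge CR\delta$. The others contribute at most $C(R/\rho)^C\delta^\alpha$. Taking $\rho=R^{-d-1}$ and $R$ a small power of $1/\delta$, we see that $\Theta$ is H\"older continuous.
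\medskip

\noindent\textsc{Step 2: the kernel.} By \eqref{e:Kf} and polar coordinates,
\[ r^{2s}\int_{|\xi|>r}|K_{z_1}-K_{z_2}|\dd\xi\le C\int_{\R^d}|f(t_1,x_1,v_1+p)-f(t_2,x_2,v_2+p)|\,|p|^{\gamma+2s}\dd p. \]
Let $v_1,v_2$ stay in a fixed ball. For large $N$, the region $|p|>N$ contributes at most $CN^{\gamma+2s-2}$. Those $|p|\le N$ for which $(x_1,v_1+p)$ is within $\rho$ of the grazing set lie in a slab of width $CN\rho$. Their contribution tends to zero with $\rho$, because $f$ is bounded and $|p|^{\gamma+2s}$ is locally integrable. By Proposition~\ref{p:away}, the remaining part is at most $C(N,\rho)|z_1-z_2|^{\alpha(N)}$. Choosing first $N$, then $\rho$, and then $|z_1-z_2|$, we obtain Assumption~\ref{a:cont} with a modulus that depends only on the data.

We conclude by applying Theorem~\ref{t:linear} on the time interval $(t_*/2,T)$.
\end{proof}

\end{document}
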